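\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\sss}{\mathbb{S}}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\G}{\mathcal{G}}

\title{The genera of Lefschetz fibrations on a fixed 4--manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the total space of a Lefschetz fibration over the sphere does not bound the genus of its fibres. Every closed symplectic 4--manifold has a single blow-up which carries Lefschetz fibrations of arbitrarily large genus. We also find exactly which genera occur on the elliptic surfaces $E(n)$, and on all non-spin minimal simply connected elliptic surfaces with $b_2^+>1$. For instance every positive genus occurs on $E(3)$, and every positive genus except two on $E(4)$.
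\end{abstract}

\section{Statement of Results}

For a closed oriented 4--manifold $X$, write $\G(X)$ for the set of genera of the non-trivial, relatively minimal Lefschetz fibrations $X\to\sss^2$. Donaldson's pencils have large genus, but they become fibrations only after a number of blow-ups which grows with the genus. They therefore do not tell us whether $\G(X)$ can be infinite.

This question arises in the work of Lee and Serv\'an on the symplectic analogue of the Mordell conjecture \cite{LS}. They bound the self-intersection of a section, and for $b_2^+=1$ the number of homology classes of sections, in terms of $X$ and the genus. They point out that no upper bound for the genus on a fixed total space is known \cite[Remark 1.3]{LS}. We show that there is none, whichever symplectic manifold one starts from.

\begin{Thm}\label{main}
For every closed symplectic 4--manifold $X$ there is an integer $N$ such that $\G(X\# N\cpb)$ is infinite. The fibrations may be chosen to have two disjoint sections of square $-1$. For $X=\cp$ one can take $N=27$.
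\end{Thm}

\noindent Some blowing up is needed in general: on a $K3$ surface the adjunction formula allows only genus one. On other minimal elliptic surfaces no blowing up is needed, and we can compute the genera. Let $E(n)_{p,q}$ be the relatively minimal simply connected elliptic surface with Euler number $12n$ and multiple fibres of coprime orders $p,q\geq1$. Thus $E(n)=E(n)_{1,1}$.

\begin{Thm}\label{elliptic}
Let $X=E(n)_{p,q}$ with $n\geq2$, and suppose that $k=npq-p-q$ is positive, that is, $X$ is not a $K3$ surface.
\begin{enumerate}
\item If $g\geq2$ lies in $\G(X)$ then $k$ divides $2g-2$.
\item Every $g=1+jk$ with $j\geq1$ lies in $\G(X)$.
\item If $X=E(n)$ with $n$ even, and $d\geq1$, then $1+dk/2$ lies in $\G(X)$ if and only if $d\geq2$. These fibrations may be chosen to have sections.
\end{enumerate}
\end{Thm}

\noindent The surface is spin exactly when $k$ is even. So the first two statements give all the genera $g\geq2$ on the non-spin surfaces, and the third completes the list for $E(n)$.

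\begin{Cor}
\begin{itemize}
\item For $n\geq3$ we have
$$\G(E(n))=\{1\}\cup\{\,1+\tfrac12 d(n-2)\ :\ d\geq2,\ dn \text{ even}\,\}.$$
\item $E(3)$ carries a Lefschetz fibration of every positive genus, and $E(4)$ of every positive genus other than two.
\end{itemize}
\end{Cor}

\noindent In the last section we give a surface of general type with fibrations of every genus $g\geq4$. We also show that the Lee--Serv\'an bound on the self-intersection of sections is asymptotically sharp. We do not decide whether that self-intersection is bounded in terms of $X$ alone. For spin elliptic surfaces with multiple fibres, we leave open the genera for which $(2g-2)/k$ is odd.

Several ingredients have earlier sources. Pencils of unbounded genus on a fixed algebraic surface, with no condition on the singular fibres, appear in Lins Neto's examples for the Painlev\'e problem \cite{LN}. The quotient surfaces of Section 4 are standard isotrivial fibrations \cite{Serrano}. The gluing in Section 3, which splits multiple components into nodal fibres, is in the spirit of Fintushel and Stern's fibrations on the knot surgery manifolds $E(n)_K$ \cite{FS2}. In their examples the genus grows with the knot, and the manifold changes with it. In a different direction, Lee and Serv\'an construct infinitely many inequivalent pencils of the \emph{same} genus on ruled surfaces \cite{LS2}.

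\section{Background on Lefschetz fibrations}

Call a smooth map from an oriented 4--manifold to an oriented surface a \emph{Lefschetz map} if it has finitely many critical points, each modelled on $z_1^2+z_2^2$ in orientation-preserving complex charts. A \emph{Lefschetz fibration} is a Lefschetz map from a closed connected 4--manifold to $\sss^2$ satisfying three further conditions: the fibres are connected, there is at least one critical point and at most one in each fibre, and no vanishing cycle is null-homotopic. The last condition is relative minimality, and says that no fibre contains a sphere of square $-1$. A genus $g$ fibration with $\delta$ critical points has
\begin{equation}\label{euler}
e(X)=4-4g+\delta .
\end{equation}
A general reference is \cite{GS}. We shall often produce maps with worse critical points and then apply the following standard lemma.

\begin{Lem}\label{morse}
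Let $\Phi\colon X\to\sss^2$ be a smooth map from a closed oriented 4--manifold, with finitely many critical points. Suppose $\Phi$ is holomorphic in orientation-preserving charts near each of them. Then $\Phi$ can be changed, in arbitrarily small neighbourhoods of these points, to a Lefschetz map with distinct critical values and the same regular fibre.
\end{Lem}

\begin{proof}
In each chart add a small generic complex linear function, multiplied by a cut-off equal to $1$ near the critical point. Where the cut-off varies, the map remains a submersion. Where it equals $1$, the new critical points are non-degenerate. Small constants, cut off in the same way, separate the critical values. Fibres away from the old critical values are unchanged.
\end{proof}

We use the following results on elliptic surfaces and symplectic 4--manifolds.

\begin{itemize}
\item[(A)] A relatively minimal elliptic surface over $\pp^1$, with Euler number $12n>0$ and multiple fibres of coprime orders $p,q$, is diffeomorphic to $E(n)_{p,q}$ \cite[Section 8.3]{GS}.

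\item[(B)] The elliptic fibre class of $E(n)_{p,q}$ is $T=pq\,t$ with $t$ primitive. For $n\geq2$ the Seiberg--Witten basic classes have the form $it$ with $|i|\leq k$, and they include $\pm kt$. On $E(n)$ they are all the classes $iT$ with $|i|\leq n-2$ and $i\equiv n \bmod 2$ \cite{FS1}.

\item[(C)] A minimal K\"ahler surface with $p_g>0$ contains no smoothly embedded sphere of square $-1$ \cite{Brussee}. On such a surface relative minimality is automatic.

\item[(D)] Let $(X,\omega)$ be symplectic with $b_2^+>1$ and canonical class $K$. Then $K$ is a basic class. Every basic class $\kappa$ satisfies $|\kappa\cdot\omega|\leq K\cdot\omega$, with equality only for $\kappa=\pm K$ \cite{T1}. If $A\neq0$ and $2A-K$ is basic, then for every compatible $J$ the class $A$ is a sum of classes of $J$--holomorphic curves with positive multiplicities \cite{T2}.

\item[(E)] A Lefschetz fibration of genus at least two has a symplectic form for which the fibres are symplectic \cite[Theorem 10.2.18]{GS}. There is a compatible $J$ which makes the projection pseudoholomorphic \cite[Section 2]{Smith}.

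\item[(F)] Every closed symplectic 4--manifold has a blow-up carrying a Lefschetz fibration with two disjoint sections of square $-1$. To see this, make the symplectic class integral and blow up the base points of a Donaldson pencil of large degree \cite{Donaldson}. For relative minimality see \cite[Section 2]{Smith} and \cite{Smith2}.
\end{itemize}

\medskip\noindent\textbf{A sketch of the proof of Theorem \ref{main}}

\begin{enumerate}
\item Composing a fibration with a degree $d$ map of the base leaves the total space unchanged. However, it disconnects the general fibre into $d$ pieces and creates multiple components.

\item Cremona transformations give a single smooth rational 4--manifold ruled in infinitely many ways, whose rulings have unbounded degree $d$ on a line.

\item We sum two copies of this manifold, along the line, to the two sections. The effect on the total space is a fixed number of blow-ups. The rulings join up the $d$ pieces of the fibre.

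\item A fibre with two discs removed double covers a disc. This covering map splits each multiple component into isolated holomorphic critical points.
\end{enumerate}

\section{Gluing in rational surfaces}

\begin{Lem}\label{cremona}
For arbitrarily large $d$ there is a blow-up $R$ of $\cp$ at ten distinct points, a line $L$ missing those points, and a holomorphic map $c\colon R\to\pp^1$ with the following properties.
\begin{itemize}
\item The general fibre is a sphere meeting $L$ in $d$ points.
\item Each singular fibre consists of two spheres crossing at a node. Both spheres meet $L$, and they do so transversely and away from the node.
\item The map $c$ has a section of square $-1$ disjoint from $L$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $b\colon R_0\to\cp$ blow up the base points of a general cubic pencil. Write $E_1,\dots,E_9$ for the exceptional curves and $H$ for the class of a line. The curves $E_i$ are sections of the elliptic fibration on $R_0$, whose Mordell--Weil group is free of rank eight. Let $\tau$ be translation by a non-zero element of this group.

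For fixed $i$ the $(-1)$--curves $\tau^jE_i$ are pairwise distinct. Only finitely many classes of square $-1$ have a given degree against $H$. Hence $m_i=H\cdot\tau^jE_i$ tends to infinity with $j$. Take $j$ so large that all the $m_i$ are positive.

The map $b'=b\circ\tau^{-j}$ is a second blow-down to the plane. It contracts the curves $\tau^jE_i$, and its line class is $H'=\tau^j_*H$. Since $3H'=-K+\sum\tau^jE_i$, the number $d=H\cdot H'$ satisfies $3d=3+\sum m_i$. So $d$ also tends to infinity.

Let $R$ be the blow-up of $R_0$ at a general point $o$, and let $c$ be $b'$ followed by projection from $b'(o)$. The new exceptional curve is a section, and the general fibre has degree $d$ against $H$. There are nine singular fibres. Each consists of a curve $\tau^jE_i$ and the proper transform of a curve through $o$. Neither curve is contracted by $b$, so both have positive degree. A general line $L$ now has the stated properties.
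\end{proof}

\begin{Prop}\label{glue}
Let $f\colon Y\to\sss^2$ be a genus $g_0$ Lefschetz fibration with disjoint sections $S_1,S_2$ of square $-1$. For each $d$ given by Lemma \ref{cremona}, the manifold $Y\#18\cpb$ has a Lefschetz fibration of genus $d(g_0+1)-1$ with two disjoint sections of square $-1$.
\end{Prop}

\begin{proof}
Let $h=c|_L\colon L\to\pp^1$. This map has degree $d$, and none of its branch values is a critical value of $c$.

\medskip\noindent\emph{A normal form along $L$.}
About each ramification point of $h$ choose a disc $\Delta=\{|z|\leq2\}$ in $L$, and a chart on $\pp^1$, in which $h=z^m$ with $m\geq2$. Take these discs to be disjoint and small, with images avoiding the critical values of $c$.

Extend $z$ holomorphically off $L$ and put $x=c-z^m$. The function $x$ vanishes on $L$, and $dx=dc\neq0$ at the ramification point. So, for $\Delta$ small, $(z,x)$ is a chart in which $L=\{x=0\}$. Choose a tubular neighbourhood of $L$, with projection $\mathrm{pr}$, which agrees with these charts. Write $|x|$ for a norm on its fibres extending the coordinate norms.

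Let $\beta(z)$ be a cut-off equal to $1$ for $|z|\leq1$ and to $0$ near $\partial\Delta$. Near $L$ define
$$c_0=z^m+\beta(z)x\quad\text{over each }\Delta,\qquad c_0=h\circ\mathrm{pr}\quad\text{elsewhere}.$$
The maps $c$ and $c_0$ agree on $L$, and also over the discs $\{|z|\leq1\}$. For small $r$, interpolate between them along short geodesics of $\pp^1$, using a function of $|x|$. This gives a map $c_1$ equal to $c_0$ for $|x|\leq2r$ and to $c$ for $|x|\geq3r$.

The function $|x|$ is constant along the horizontal spaces of a unitary connection. In those directions the derivative of $c_1$ is therefore $dh+O(r)$, which is invertible off the discs $\{|z|<1\}$. The same holds throughout the obvious homotopy from $c$ to $c_1$. So no critical points are created. Away from a small neighbourhood of the sets $h(\Delta)$, the fibres of $c_1$ are isotopic to those of $c$, and they meet $\{|x|\leq2r\}$ in $d$ normal discs. Put
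$$R^\circ=R\setminus\{|x|<r\}.$$

\medskip\noindent\emph{The manifold.}
Identify the base of $f$ with $L$, preserving orientation. Do this so that $h$ sends the critical values of $f$ to distinct points, away from the sets $h(\Delta)$ and the critical values of $c$. Remove tubular neighbourhoods of $S_1$ and $S_2$ whose normal discs lie in fibres of $f$. What remains is a manifold $Y^\circ$, fibred over $L$, whose regular fibre $F^\circ$ has genus $g_0$ and two boundary circles.

Since $S_i^2=-1$ and $L^2=1$, we can attach a copy of $R^\circ$ to each boundary component of $Y^\circ$ by a circle bundle map covering the identity of $L$. Call the resulting oriented manifold $Z$. Each attachment replaces a punctured $\cpb$ by a 4--ball blown up ten times. Hence $Z\cong Y\#18\cpb$, whatever the value of $d$.

\medskip\noindent\emph{The map.}
Over each $\Delta$ choose a trivialisation $Y^\circ|_\Delta\cong\Delta\times F^\circ$ in which the coordinate $x$ from each copy of $R^\circ$ extends to a collar coordinate on the corresponding boundary circle of $F^\circ$. The surface $F^\circ$ is a double cover of a disc branched at $2g_0+2$ points. So there is an orientation-preserving double branched cover
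$$u\colon F^\circ\longrightarrow\{|x|\leq r\}$$
which agrees with $x$ near both boundary circles. Define $\Phi\colon Z\to\pp^1$ by
$$\Phi=\begin{cases}
c_1&\text{on the two copies of }R^\circ,\\
z^m+\beta(z)u&\text{on each }\Delta\times F^\circ,\\
h\circ f&\text{on the rest of }Y^\circ.
\end{cases}$$
These formulae fit together smoothly.

Consider the critical points in $\Delta\times F^\circ$. For $|z|\geq1$ the derivative in the $z$--direction is invertible once $r$ is small, since $|u|\leq r$. For $|z|\leq1$ we have $\Phi=z^m+u$, which is critical only where $z=0$ and $u$ is ramified. There it has the form $z^m+w^2+\text{const}$ in oriented complex coordinates. All other critical points of $\Phi$ are nodes of $c$ or of $f$. We may therefore apply Lemma \ref{morse}, perturbing $z^m$ to $z^m+\epsilon z$, to obtain a Lefschetz map.

A general fibre consists of two spheres, each with $d$ holes, joined by $d$ copies of $F^\circ$. It is connected, with Euler number $2(2-d)-2dg_0$. Its genus is thus $d(g_0+1)-1$. The section of $c$ in each copy of $R^\circ$ is untouched by all the modifications, and these give the two sections of square $-1$.

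\medskip\noindent\emph{Relative minimality.}
There are three kinds of vanishing cycle.
\begin{itemize}
\item A vanishing cycle of $f$ lies in a copy of $F^\circ$. It is either non-separating there or has positive genus on both sides. So it remains essential.

\item A vanishing cycle of $c$ divides the $d$ holes of one sphere into two non-empty sets, because both components of the singular fibre meet $L$. The two sides are connected through the other sphere, so the cycle is non-separating.

\item The remaining cycles lie in pieces $\{z^m+u=\zeta\}$ with $|\zeta|<r$. Projection to $z$ makes such a piece a double cover of a disc, branched at $m(2g_0+2)\geq4$ points. The vanishing cycles are lifts of arcs joining two branch points. Each meets the lift of another such arc exactly once, and so is non-separating.
\end{itemize}
Hence the Lefschetz map is a Lefschetz fibration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
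Apply Proposition \ref{glue} to the blow-up $Y$ of $X$ given by (F). For $X=\cp$ take $Y=E(1)=\cp\#9\cpb$.
\end{proof}

\section{Fibrations on elliptic surfaces}

We now prove the existence statements of Theorem \ref{elliptic}. The first construction gives holomorphic maps with four non-reduced fibres, so we begin by splitting such fibres. Monodromy factorisations of this kind go back to Matsumoto and Korkmaz \cite{Matsumoto,Korkmaz}. Here we also need to know that the splitting does not change the 4--manifold.

\begin{Lem}\label{split}
Let $s$ be a holomorphic involution of a compact Riemann surface $C$, with at least one fixed point. Let $V$ be the minimal resolution of $(C\times\Delta)/(s,-1)$, where $\Delta$ is the closed unit disc with coordinate $z$. Then $V$ has a Lefschetz map to the disc which agrees with $\zeta=z^2$ near $\partial V$.
\end{Lem}

\begin{proof}
Let $B=C/s$ and let $P\subset B$ be the branch set. It has an even number $2l\geq2$ of points. By the Riemann existence theorem, some Riemann surface of the same genus as $B$ carries a meromorphic function $\rho$ of degree $2l$ with simple poles and simple ramification. Identify that surface with $B$ by an orientation-preserving diffeomorphism which takes the poles to $P$ and is holomorphic near them. This change of complex structure on $B$ alters neither the smooth manifold $V$ nor the map $\zeta$.

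We can now write $C=\{w^2=\sigma\}$ inside a line bundle $\mathcal L\to B$, where $\sigma$ is a section of $\mathcal L^2$ with divisor $P$. The section $\rho\sigma$ is holomorphic and does not vanish on $P$. Consider the family
$$V_\epsilon=\{\,w^2=\zeta\sigma-\epsilon\rho\sigma\,\}\subset\mathcal L\times\{|\zeta|\leq1\}.$$
The surface $V_0$ is the quotient $(C\times\Delta)/(s,-1)$, which has $2l$ nodes.

For small $\epsilon\neq0$, the surface $V_\epsilon$ is the double cover of $B\times\{|\zeta|\leq1\}$ branched along the graph $\zeta=\epsilon\rho$. It is smooth. The critical points of $\zeta$ lie over the ramification points of $\rho$, and they are non-degenerate.

The smoothing of a node is diffeomorphic to its minimal resolution \cite{Atiyah}. Near $|\zeta|=1$ the $V_\epsilon$ form a smooth family of surface bundles. So there is a diffeomorphism $V_\epsilon\cong V$ which commutes with $\zeta$ near the boundary.
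\end{proof}

\begin{proof}[Proof of Theorem \ref{elliptic}(2)]
Put $r=jpq$ and embed $\zz/r$ in an elliptic curve $E$. Let $D$ be the group of order $2r$ consisting of the translations $y\mapsto y+a$ and the reflections $s_a\colon y\mapsto a-y$, for $a\in\zz/r$. Let $u$ and $v$ be the translations by $r/p$ and $r/q$, which have orders $p$ and $q$. With $a=r/p+r/q$ we have
$$s_0\,s_1\,s_1\,s_a\,(s_0\,s_0)^{n-2}\,u\,v=1 ,$$
and the factors generate $D$. They therefore define a connected Galois cover $C\to\pp^1$ with group $D$. By the Riemann--Hurwitz formula,
$$2g(C)-2=2r\Bigl(-2+n+\bigl(1-\tfrac1p\bigr)+\bigl(1-\tfrac1q\bigr)\Bigr)=2jk .$$

Non-trivial translations act freely on $E$, so the only singularities of $(E\times C)/D$ are nodes coming from the reflections. Let $X$ be the minimal resolution. Projection to $C/D=\pp^1$ is a relatively minimal elliptic fibration. It has $2n$ fibres of type $I_0^*$, two fibres with smooth reduction and multiplicities $p$ and $q$, and no other singular fibres. Hence $e(X)=12n$, and $X\cong E(n)_{p,q}$ by (A).

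Now consider the other projection, to $E/D=\pp^1$. It is a bundle with fibre $C$ away from the four branch values of $E\to E/D$. Near each of those it has the form considered in Lemma \ref{split}, with $s$ a reflection. Every reflection is conjugate to $s_0$ or $s_1$, and both of these occur among the local monodromies of $C\to\pp^1$. So $s$ has fixed points on $C$, and the lemma applies.

We obtain a Lefschetz map on $X$ with fibre $C$. Separate its critical values by Lemma \ref{morse}. It is relatively minimal by (C), and its genus is $1+jk$.
\end{proof}

When $n$ is even, the remaining genera on $E(n)$ come from $K3$ surfaces with two elliptic fibrations. We use three standard facts \cite{Huybrechts}. Every even lattice of signature $(1,\rho-1)$ with $\rho\leq10$ is the Picard lattice of a $K3$ surface. Every isotropic class can be made nef by reflections in $(-2)$--classes and a change of sign. A primitive nef isotropic class is the fibre class of an elliptic fibration, and this fibration has no multiple fibres.

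\begin{Lem}\label{k3}
For each $d\geq2$ there is a $K3$ surface with two elliptic fibrations $\pi,\pi'$ whose fibre classes satisfy $T\cdot T'=d$. All fibres of $\pi'$ are reduced and irreducible, and $\pi'$ has a section contained in a fibre of $\pi$.
\end{Lem}

\begin{proof}
Take the Picard lattice with basis $T',S,v$, where
$$T'^2=0,\qquad T'\cdot S=1,\qquad S^2=-2,\qquad v^2=-2d^2,$$
and $v$ is orthogonal to $T'$ and $S$. We may assume that $T'$ is nef. The primitive class $T=2dT'+dS+v$ satisfies $T^2=0$, $T\cdot T'=d$ and $T\cdot S=0$.

Let $\Gamma=aT'+bS+cv$ be a smooth rational curve. Then $b=\Gamma\cdot T'\geq0$, and $\Gamma^2=-2$ gives
$$ab=b^2+d^2c^2-1 .$$
Since $d\geq2$ this forces $b>0$. So the fibration $\pi'$ defined by $T'$ has no reducible fibres. The same equation gives
$$b\,(\Gamma\cdot T)=d\,b\,(a-2dc)=d\bigl((b-dc)^2-1\bigr).$$
If this were negative we would have $b=dc$ and $b(a-2dc)=-1$, which is impossible for $d\geq2$. Hence $T$ is nef, and it defines $\pi$.

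Finally $S$ is effective by Riemann--Roch. As $S\cdot T'=1$, it is the sum of a section of $\pi'$ and $i\geq0$ fibres. Computing $S^2$ gives $i=0$. Since $S\cdot T=0$, this section lies in a fibre of $\pi$.
\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{elliptic}(3)]
Write $n=2m$. Take the surface of Lemma \ref{k3}, and pull back $\pi$ by the cyclic cover of $\pp^1$ of degree $m$ branched at two regular values. The result $X$ is a relatively minimal elliptic surface with Euler number $24m$ and no multiple fibres. So $X\cong E(n)$ by (A).

Let $\Phi$ be the composite of $\pi'$ with the covering map. No fibre of $\pi'$ is contained in the branch locus, so all fibres of $\Phi$ are reduced. Its critical points are therefore isolated. A general fibre is an $m$--fold cover of an elliptic curve, totally ramified at $2d$ points. It is connected, of genus $1+d(m-1)=1+dk/2$.

The curve $S$ misses the branch locus and lifts to sections of $\Phi$, which necessarily avoid the critical points. Now apply Lemma \ref{morse} and (C).
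\end{proof}

\section{Obstructions}

Let $f$ be a Lefschetz fibration of genus $g\geq2$ on $X=E(n)_{p,q}$, with fibre class $F$. Choose $\omega$ and $J$ as in (E), and let $K$ be the canonical class.

\begin{proof}[Proof of Theorem \ref{elliptic}(1)]
By (B) and (D) we have $K=it$ with $|i|\leq k$. The basic class $kt$ then satisfies $|kt\cdot\omega|\geq K\cdot\omega$, so the equality case of (D) gives $K=\pm kt$. The adjunction formula for the fibre reads $2g-2=K\cdot F=k\,|t\cdot F|$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{elliptic}(3)]
Let $X=E(n)$ with $n\geq4$ even, and suppose that $2g-2=n-2$. Choose the sign of $T$ so that $K=(n-2)T$. Then $T\cdot F=1$.

The class $2T-K$ is basic by (B). So by (D), $T$ is a sum of classes of $J$--holomorphic curves with positive multiplicities. Since $f$ is pseudoholomorphic and $T\cdot F=1$, exactly one of these curves is not contained in a fibre. It has multiplicity one and degree one over the base, so it is a section $S$.

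The components of a reducible fibre have square $-1$, whereas the intersection form of $X$ is even. So all fibres are irreducible, and $T=S+aF$ for some integer $a\geq0$. From $T^2=0$ we get $S^2=-2a$, and then $T\cdot S=-a$. The adjunction formula for the sphere $S$ becomes
$$-2=K\cdot S+S^2=-(n-2)a-2a=-na .$$
This is impossible for $n\geq4$.
\end{proof}

\section{Further applications}

The argument with $K3$ surfaces also applies in general type. Let $B$ be the fibre product of the double covers of $\cp$ branched along a smooth sextic and a transverse smooth conic. Such pairs of curves form a connected family, so the diffeomorphism type of $B$ is independent of the choices. The canonical class is the pullback of a line. Thus $B$ is minimal of general type, with $K^2=p_g=4$.

\begin{Prop}
The surface $B$ has a Lefschetz fibration of every genus $g\geq4$.
\end{Prop}

\begin{proof}
Put $d=g-1$. Take a $K3$ surface whose Picard lattice has a basis with $H^2=2$, $H\cdot T=d$ and $T^2=0$. The equation $(aH+bT)^2=-2$ forces $db=\pm2$, so there are no $(-2)$--classes.

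After a change of sign, therefore, $H$ is ample and presents the surface as a double plane branched along a smooth sextic. Also $T$ defines an elliptic fibration with reduced irreducible fibres. The double cover branched along the preimage of a general conic is $B$. The elliptic fibration pulls back to a map on $B$ with reduced fibres. Its general fibre is a double cover of an elliptic curve branched at $2d$ points, and so has genus $d+1$. Apply Lemma \ref{morse} and (C).
\end{proof}

Restricting the monodromy can restore a bound on the genus. Let $\lambda$ be the degree of the Hodge bundle of a Lefschetz fibration on $X$. Smith's formula $\sigma(X)=4\lambda-\delta$ \cite{Smith}, together with (\ref{euler}), gives
$$\lambda=\chi_h+g-1,\qquad\text{where }\chi_h=\tfrac14\bigl(e(X)+\sigma(X)\bigr).$$

\begin{Cor}
If $X$ has even intersection form, at most two genera occur among its hyperelliptic Lefschetz fibrations of genus at least two. On $E(n)$ with $n$ even, only $g=n-1$ can occur.
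\end{Cor}

\begin{proof}
All fibres are irreducible. So Endo's signature formula \cite{Endo} gives $(8g+4)\lambda=g\delta$, that is,
$$(8g+4)(\chi_h+g-1)-g\bigl(e(X)+4g-4\bigr)=0 .$$
The left side is a quadratic in $g$ with leading coefficient $4$. For $E(n)$ it equals $4(g-1)(g+1-n)$.
\end{proof}

We return finally to sections. Lee and Serv\'an prove that every section satisfies $-S^2<\delta$ \cite[Lemma 1.2]{LS}. By (\ref{euler}) and Theorem \ref{main}, the right side is not bounded in terms of the total space. Nor can $\delta$ be replaced by $c\,\delta$ for a universal constant $c<1$, as we now show. The argument uses the daisy relation \cite{EMV}; compare the very negative sections constructed in \cite{BKM}.

\begin{Prop}
For each $g\geq2$ there is a genus $g$ Lefschetz fibration with $\delta=8g(2g+1)$ singular fibres which has sections of square $-2-(2g-2)j$ for all $0\leq j\leq8g+4$. The last of these satisfies $-S^2>(1-1/g)\,\delta$.
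\end{Prop}

\begin{proof}
Work on a genus $g$ surface with one boundary circle $\partial$. Let $t_1,\dots,t_{2g}$ be the Dehn twists along a standard chain of curves, and put
$$M=t_1t_3\cdots t_{2g-1},\qquad M'=t_2t_4\cdots t_{2g}.$$
Both $MM'$ and $M'M$ are conjugate to $t_1\cdots t_{2g}$. The chain relation therefore gives $(MM')^{4g+2}=(M'M)^{4g+2}=t_\partial$.

Write the first of these words as $M_1\cdots M_N$, where $N=8g+4$, and put $P_i=M_1\cdots M_{i-1}$. Then
$$t_\partial^2=M_1\cdots M_NM_N\cdots M_1=\bigl(P_NM_N^2P_N^{-1}\bigr)\cdots\bigl(P_1M_1^2P_1^{-1}\bigr).$$
Capping off $\partial$ gives a Lefschetz fibration with $2gN=8g(2g+1)$ singular fibres.

Each bracket is the square of the multitwist along $g$ disjoint curves. Their complement is a sphere with $2g$ holes besides $\partial$. On this sphere the daisy relation gives
$$t_{x_1}\cdots t_{x_{2g}}=t_\partial^{\,2g-2}\cdot P_iM_i^2P_i^{-1},$$
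where $x_l$ encloses $\partial$ and the $l$-th hole. Once $\partial$ is capped off, $x_l$ is isotopic to the boundary of that hole. So substituting the left side for the bracket leaves the closed fibration unchanged.

Making this substitution in $j$ of the brackets lifts the monodromy to a factorisation of $t_\partial^{\,2+(2g-2)j}$. Such a lift defines a section of square $-2-(2g-2)j$.
\end{proof}

\end{document}
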